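\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks
\begin{document}

\title[Failure of Gibbs measure evolution on the 3d ball]{Failure of Gibbs measure evolution for supercritical radial wave equations on the 3d ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of $u_{tt}-\Delta u+\partial_uG(x,u)=0$ on the unit ball of $\mathbb{R}^3$ with Gibbs distributed data, where $G\geq0$ and $|\partial_u^2G|\lesssim(1+|u|)^\alpha$. For $\alpha<4$, the range of Bourgain and Bulut, the data determine the evolution. We prove that this exponent is sharp. For every $\alpha>4$ we give an explicit $G$ whose Gibbs measure is equivalent to the free measure and is preserved by global random solutions with nonlinear smoothing. Yet no such solution with finite speed of propagation is a function of its initial data, and almost every datum has uncountably many solutions. Thus a Hamiltonian equation without noise can have an intrinsically stochastic equilibrium dynamics.
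\end{abstract}
\maketitle

\section{Introduction}

Since the works \cite{B1,B2}, the guiding expectation about invariant Gibbs measures has been that a Hamiltonian equation whose Gibbs measure can be constructed should have a flow on almost all data. This has been confirmed in increasingly singular settings, see for instance \cite{BB,DNY,BDNY}. Compactness gives, in much greater generality, random solutions which have the Gibbs law at every time \cite{AC,BTT,AFS}, but it leaves open whether they are determined by their data. The purpose of this paper is to show that they need not be. We work with the radial wave equation on the three dimensional ball, and we find that determinism can fail as soon as the growth of the nonlinearity passes the exponent reached by Bourgain and Bulut \cite{BB}.

\subsection{The initial value problem}

Let $B$ be the unit ball of $\mathbb{R}^3$. We consider real radial solutions of
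\begin{align*}
(NLW)\qquad u_{tt}-\Delta u+\partial_uG(x,u)=0,\qquad u|_{\partial B}=0.
\end{align*}
We call $G$ \emph{admissible of order $\alpha$} if it is continuous, radial in $x$, $C^2$ in $u$, and
\begin{align*}
G\geq0,\qquad G(x,0)=0,\qquad|\partial_u^2G(x,u)|\leq C(1+|u|)^\alpha.
\end{align*}
The model case is the pure power $|u|^{\alpha+2}/(\alpha+2)$. Put $r=|x|$, $v=ru$, $g(r,v)=r^2G(r,v/r)$ and $b=\partial_vg$. The equation becomes
\begin{align}
v_{tt}-v_{rr}+b(r,v)=0,\qquad v(t,0)=v(t,1)=0,\label{eq}
\end{align}
with Hamiltonian $\int_0^1(\frac12v_t^2+\frac12v_r^2+g(r,v))\,dr$. A \emph{solution} with datum $\phi=(v_0,v_1)$ is a continuous function $v$ on $[0,\infty)\times[0,1]$ satisfying the Duhamel formula
\begin{align}
v=S(t)\phi+y,\qquad y(t,r)=-\int_0^t\!\!\int_0^1K(t-t',r,r')\,b(r',v(t',r'))\,dr'dt',\label{duh}
\end{align}
with an absolutely convergent integral. Here $S(t)\phi$ is the linear solution and $K$ is the Dirichlet wave kernel. The derivative $v_t(t)$ is a distribution on $(0,1)$.

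Under the free measure $\mu_F$, the position $v_0$ is a Brownian bridge and $v_1$ is an independent white noise. This is the class of data used in \cite{BB}. The \emph{Gibbs measure} is
\begin{align}
\mu=\lim_{m\to\infty}\mu_m,\qquad d\mu_m=Z_m^{-1}\exp\Big(-\int_{1/m}^1g(r,v_0(r))\,dr\Big)d\mu_F,\label{gibbs}
\end{align}
whenever the limit exists in total variation.

Let $C_T=\{t\geq0,\ t+r\leq T\}$. A \emph{Gibbs solution} is a probability law for a pair $(\phi,v)$, with $v$ a solution with datum $\phi$, which has two properties.
\begin{itemize}
\item \emph{Invariance.} For every $t\geq0$, the pair $(v(t),v_t(t))$ has law $\mu$.
\item \emph{Finite speed of propagation.} Let $\mathbf{P}_\phi$ be the conditional law of $v$ given $\phi$. For $T\leq1/2$, the law of $v|_{C_T}$ under $\mathbf{P}_\phi$ depends only on the restriction of $\phi$ to $r\leq T$, up to null sets.
\end{itemize}
A flow which preserves $\mu$ and has finite speed of propagation gives a Gibbs solution in which every $\mathbf{P}_\phi$ is a Dirac mass.

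\subsection{Discussion of the main results}

For the pure power, Burq and Tzvetkov constructed the dynamics for $\alpha<2$ and then for $\alpha<3$ \cite{BT1,BT2}. Bourgain and Bulut \cite{BB} proved that the Galerkin approximations converge for all $\alpha<4$, and that the nonlinear part of the limit is smoother than the data. They stopped at $\alpha=4$, where the potential energy becomes infinite almost surely. Their work leaves open whether the obstacle there lies only in the construction of the measure, or in the dynamics itself.

\vspace{0.15in}
\noindent{\bf $1.2.1.$ The range $\alpha<4$.} Below the threshold only the growth of $G$ matters. The following is a simple variant of the theorem of \cite{BB}, included for comparison.

\begin{theorem}\label{thm1}
Let $G$ be admissible of order $\alpha<4$. Then $\mu$ exists, and $\mu$-almost every datum has exactly one solution which is locally H\"older continuous of every order less than $1/2$. These solutions define a flow preserving $\mu$.
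\end{theorem}

\noindent{\bf $1.2.2.$ The range $\alpha>4$.} Our main result concerns the potential
\begin{align}
G(x,u)=|x|^{-3-\theta^2}\sum_{j=0}^{n-1}\sin^8\big(2^{j/n}|x|^{\frac12-\theta}u\big),\label{G}
\end{align}
where $n$ is a large absolute constant and $\theta>0$ is small.

\begin{theorem}\label{thm2}
Fix $\alpha>4$. If $\theta$ is sufficiently small, then \eqref{G} is admissible of order $\alpha$, and the following hold.
\begin{enumerate}
\item[(i)] The Gibbs measure $\mu$ exists and is equivalent to $\mu_F$. Its density lies in $L^p(\mu_F)$ for all $p<\infty$.
\item[(ii)] Gibbs solutions exist. There is $\sigma>0$ such that every Gibbs solution satisfies $v-S(t)\phi\in C^{\frac12+\sigma}(C_{1/2})$ almost surely.
\item[(iii)] For every Gibbs solution, every $T\in(0,1/2]$ and $\mu$-almost every $\phi$, the law of $v|_{C_T}$ under $\mathbf{P}_\phi$ has no atoms.
\end{enumerate}
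\end{theorem}

Let $v_m$ be the solution with the nonlinearity switched off on $r\leq1/m$. It is unique, and its flow preserves $\mu_m$.

\begin{corollary}\label{cor}
For the equation of Theorem \ref{thm2}, there is no flow with finite speed of propagation which preserves $\mu$. Almost every datum has uncountably many solutions with the smoothing property in (ii). For $T\in(0,1/2]$, no subsequence of $(v_m)$ converges uniformly on $C_T$ for a set of data of positive measure.
\end{corollary}

So the usual signs of a good theory are all present: a nonnegative potential, a Gibbs measure equivalent to a Gaussian, global invariant solutions, and a remainder smoother than the linear wave. They do not imply uniqueness. The potential \eqref{G} is smooth for $x\neq0$. Replacing $8$ by a larger even integer makes it as differentiable at $x=0$ as we like, with the same proof.

We know of no earlier proof that the Gibbs dynamics of a Hamiltonian equation fails to be deterministic. The probabilistic ill-posedness results discussed by Oh and Tzvetkov \cite{OT} are of another kind: they concern discontinuity at zero for renormalized Gaussian data. For recent positive results on the ball, see \cite{BCST}. The phenomenon in Theorem \ref{thm2} is called spontaneous stochasticity. It was proposed for fluids by Lorenz \cite{L}, studied for thermal noise in \cite{BMEG}, and proved for a discrete multiscale model by Mailybaev and Raibekas \cite{MR}. The loss of strong solutions along a sequence of scales also recalls Tsirelson's example \cite{T}.

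The theorem has limits. Our potential depends on $x$ and is not convex in $u$, and we do not decide what happens for the pure power with $\alpha\geq4$. We also make no claim about Galerkin approximations, which lack finite speed of propagation.

The mechanism is as follows. At distance $\rho$ from the origin, $v$ has size $\rho^{1/2}$, while the force oscillates as a function of $v$ with the shorter wavelength $\rho^{\frac12+\theta}$. Along a Brownian wave this force behaves like a space-time white noise. It moves $v$ by about $A=\rho^{-\theta^2}$ wavelengths. This is much less than $\rho^{1/2}$, which explains (i) and (ii). But two solutions which differ by one wavelength feel different noises. They then separate by many wavelengths, and the process repeats at scale $2\rho$. Each step takes time $O(\rho)$, so an arbitrarily small disturbance reaches a fixed scale in finite time.

The proof has three ingredients. First, invariance and pathwise bounds for oscillatory integrals give the smoothing estimate. Here we use ideas from regularization by noise \cite{CG,BHR} and Young integration in the plane \cite{QT}. Second, we show that the difference of two solutions is nearly a martingale along outgoing rays, and we compute its bracket. This uses correctors, as in \cite{PSV}, together with the fact that different radii oscillate at different frequencies. Third, we show that the difference does not die out. Once created it is rough, its roughness persists, and this forces a difference on later rays.

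\section{Preliminary remarks and fundamental estimates}

\subsection{The linear equation}

The Dirichlet kernel is
\begin{align*}
K(t,r,r')=\tfrac12\sum_{j\in\mathbb{Z}}\big(\one_{|r-r'+2j|<t}-\one_{|r+r'+2j|<t}\big).
\end{align*}
On a bounded time interval $[0,T]$, for $J\subset[0,T]$ and $d=|t_1-t_2|+|r_1-r_2|$, it satisfies
\begin{align}
\int_J|K(t,r,r')|\,dt&\lesssim\min(r,r',|J|),\label{K1}\\
\int_0^T|K(t_1-t,r_1,r')-K(t_2-t,r_2,r')|\,dt&\lesssim\min(r',d).\label{K2}
\end{align}

Call $g$ \emph{tame} if $g$, $\partial_vg$ and $\partial_v^2g$ are bounded. Then \eqref{eq} has a unique global flow, which preserves the probability measure proportional to $\exp(-\int_0^1g\,dr)\mu_F$. This is classical, see \cite{Z}. Indeed, the Galerkin flows preserve their Gibbs measures by Liouville's theorem. They converge in $C_t(L^2\times H^{-1})$ for every datum, because $b$ is globally Lipschitz.

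We encode a datum by the function $\beta(\pm r)=\frac12\big(\int_0^rv_1\pm v_0(r)\big)$. In the null coordinates $\xi=t+r$, $\eta=t-r$ we have $C_T=\{|\eta|\leq\xi\leq T\}$. On $C_{1/2}$, formula \eqref{duh} reads
\begin{align}
v(\xi,\eta)=\beta(\xi)-\beta(\eta)+y(\xi,\eta),\qquad y(\xi,\eta)=-\frac14\int_{|\eta|}^\xi\int_{-\xi'}^\eta b\,d\eta'd\xi'.\label{null}
\end{align}
Let $\Pp$ be the law under which $\beta|_{[-1/2,1/2]}$ is a two-sided Brownian motion with $\E\beta(\xi)^2=|\xi|/2$. The law of this restriction under $\mu_F$ has a bounded positive density with respect to $\Pp$.

\subsection{The nonlinearity at a small scale}

Except in Section 3, $G$ is given by \eqref{G}. Thus
\begin{align*}
g(r,v)=r^{-1-\theta^2}W(r^{-\frac12-\theta}v),\qquad W(z)=\sum_{j=0}^{n-1}\sin^8(2^{j/n}z).
\end{align*}
We write $W'(z)=\sum_{\lambda\in\Lambda}w_\lambda e^{i\lambda z}$. Here $\Lambda=\{2l\cdot2^{j/n}:1\leq|l|\leq4,\ 0\leq j<n\}$ and $w_{-\lambda}=\overline{w_\lambda}\neq0$.

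Since $|W''(z)|\lesssim\min(1,z^6)$, for $4<\alpha\leq6$ we have
\begin{align*}
|\partial_u^2G|\lesssim r^{-2-2\theta-\theta^2}\big(r^{\frac12-\theta}|u|\big)^\alpha\leq|u|^\alpha
\end{align*}
when $\theta$ is small. Hence $G$ is admissible of order $\alpha$, and so of every larger order. We use many frequencies in $W$ for the sake of the following standard Diophantine bound.

\begin{lemma}\label{dio}
For real $z$, $\ \sum_{j=0}^{n-1}\sin^2(2^{j/n}z)\geq c_n\min\big(z^2,|z|^{-2/(n-1)}\big)$.
\end{lemma}

\begin{proof}
We may assume $|z|\geq2$. Let $\nu=2^{1/n}$, let $q_j$ be the integer nearest to $\nu^jz/\pi$, and let $\epsilon=\max_j|q_j-\nu^jz/\pi|$. The algebraic integer $\sum_jq_j\nu^{n-1-j}$ is nonzero and is $O(|z|)$. Its other $n-1$ conjugates are $O(\epsilon)$, because the $n$ successive powers of a nontrivial $n$th root of unity sum to zero. Its norm is at least $1$ in absolute value, so $|z|\epsilon^{n-1}\gtrsim1$.
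\end{proof}

Given a small $\rho>0$, set
\begin{align*}
N=\rho^{-\theta},\qquad A=N^\theta,\qquad V(\xi,\eta)=\rho^{-1/2}v(\rho\xi,\rho\eta).
\end{align*}
Rescale $y$ to $Y$ in the same way. We keep the name $\beta$ for the rescaled Brownian motion. With $R=(\xi-\eta)/2$, the equation becomes
\begin{align}
\partial_\xi\partial_\eta V=-AN\,a\sum_{\lambda\in\Lambda}w_\lambda e^{i\kappa_\lambda V},\label{resc}
\end{align}
where $a=\frac14R^{-\frac32-\theta-\theta^2}$, $k=R^{-\frac12-\theta}$ and $\kappa_\lambda=N\lambda k$. We use it for $1\leq\xi\leq4$ and $-4\leq\eta\leq\frac12$. There $a$ and $k$ are smooth, and $a$, $k$, $\partial_\eta k$ are comparable to $1$.

Constants in $\lesssim$ may depend on $n$ and $\theta$. We write $X\la X'$ if $|X|\leq N^{C\theta}X'$ for all $N\geq N_0(n,\theta)$, where $C$ is an \emph{absolute} constant. In particular $A\la1$. An event has \emph{overwhelming probability} if it fails with probability at most $\exp(-N^{\theta/2})$ for large $N$.

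\subsection{Oscillatory integrals}

Put $\gamma_+=\frac12+\theta$ and $\gamma_-=\frac12-\frac\theta2$. For a function $f$ of $\eta$, let $[f]$ be its H\"older seminorm of order $\gamma_-$, and let $\|f\|=\sup|f|+[f]$.

Suppose that $dX=d\beta+U\,d\xi$, that $\kappa$ is smooth and nonzero, and that $e=\exp(i\kappa X)$. It\^o's formula gives
\begin{align}
e\,d\xi=-\frac4{\kappa^2}\,de+\frac{4i}\kappa\,e\,d\beta+\frac{4i}{\kappa^2}\big(\kappa U+X\partial_\xi\kappa\big)e\,d\xi.\label{ito}
\end{align}
We shall also use this identity in the variable $\eta$, in either direction.

\begin{lemma}\label{gauss}
(a) There is an event $\Omega_\rho$ of overwhelming $\Pp$-probability, depending only on $\beta|_{[-4,1/2]}$, on which $\|\beta|_{[-4,1/2]}\|\leq N^\theta$ and the following holds. Let $\lambda\in\Lambda$, $\xi\in[1,4]$, $|p|\leq2N^\theta$, and $E(\eta)=\exp\big(i\kappa_\lambda(\xi,\eta)(p-\beta(\eta))\big)$. Then for every interval $I\subset[-4,\frac12]$ and every function $f$ on $I$,
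\begin{align}
\int_IE\,d\eta&\la N^{-1}|I|^{1/2},\label{g1}\\
\int_IfE\,d\eta&\la N^{-1}|I|^{\gamma_+}\big(\sup|f|+|I|^{\gamma_-}[f]\big).\label{g2}
\end{align}

(b) With overwhelming probability, for all $\lambda\in\Lambda$ and all rectangles $J\times I\subset[1,4]\times[-4,-1]$,
\begin{align}
\iint_{J\times I}\one_{\xi+\eta\geq0}\,e^{i\kappa_\lambda(\beta(\xi)-\beta(\eta))}\,d\xi d\eta\la N^{-2}(|I||J|)^{\gamma_+}.\label{g3}
\end{align}
\end{lemma}

\begin{proof}
(a) The bound on $\|\beta\|$ follows from Gaussian concentration. Estimate \eqref{g1} is trivial for $|I|\leq N^{-2}$. For a longer interval with left endpoint $\eta_I$, write $p-\beta(\eta)=p'-(\beta(\eta)-\beta(\eta_I))$, and regard $|p'|\leq3N^\theta$ as a parameter. For fixed parameters, \eqref{ito} writes the integral as a sum of three terms. The first is $O(N^{-2})$. The second is a martingale with bracket $O(N^{-2}|I|)$. The third is $\la N^{-1}|I|$ as long as $\sup|\beta|\leq N^\theta$. The exponential martingale inequality, and a union bound over a net of parameters with mesh $N^{-20}$, give \eqref{g1}.

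Interpolating \eqref{g1} with the trivial bound $|I|$ gives $\int_IE\la N^{-1}|I|^{\gamma_+}$. Since $\gamma_++\gamma_->1$, Young's inequality for Stieltjes integrals \cite{Y} yields \eqref{g2}.

(b) By interpolation with the trivial bound, it suffices to prove \eqref{g3} with the exponent $\frac12$. We work on $\Omega_\rho$, and stop in $\xi$ when $|\beta(\xi)|$ exceeds $N^\theta$. If $|J|\leq N^{-2}$ the claim follows from \eqref{g1}, and if $|I|\leq N^{-6}$ it is trivial. Otherwise apply \eqref{ito} on $J\cap[-\eta,\infty)$ for fixed $\eta$, and integrate in $\eta$.

By \eqref{g2}, the boundary terms at the ends of $J$ are $\la N^{-3}|I|^{1/2}$. The boundary term on $\xi+\eta=0$ is $O(N^{-2}\min(|I|,|J|))$. Again by \eqref{g2}, the $d\xi$ terms are $\la N^{-2}|I|^{1/2}|J|$, and the martingale has bracket $\la N^{-4}|I||J|$. We conclude with the exponential inequality and a net, as before.
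\end{proof}

We also need Young's inequality in the plane, see \cite{QT}. Let $\mathcal{Q}$ be a rectangle with sides at most $\ell$. Suppose that $|f|\leq1$ on $\mathcal{Q}$, and that on each rectangle $J\times I\subset\mathcal{Q}$ the horizontal, vertical and rectangular increments of $f$ are bounded by $(|J|/\ell)^{\gamma_+}$, $(|I|/\ell)^{\gamma_+}$ and $(|I||J|/\ell^2)^{\gamma_+}$ respectively. Then for bounded $E$, with suprema over $J\times I\subset\mathcal{Q}$,
\begin{align}
\sup\frac{|\iint_{J\times I}fE|}{(|I||J|)^{\gamma_+}}\lesssim\sup\frac{|\iint_{J\times I}E|}{(|I||J|)^{\gamma_+}}.\label{young2}
\end{align}

\section{Proof of Theorem \ref{thm1}: the subcritical range}

We may assume $3<\alpha<4$. Since $0\leq g\lesssim r^2(1+|v|/r)^{\alpha+2}$, the potential energy is finite almost surely. So $\mu$ exists and has a bounded density.

\emph{Uniqueness.} Two solutions in the stated class are $O(r^s)$ for every $s<1/2$, locally in time. Their difference $z$ therefore satisfies $|b(r,v)-b(r,\tilde v)|\lesssim r^{-q}|z|$ for some $q\in(\frac32,2)$. Suppose that $z=0$ up to time $t_0$, and let $D$ be the supremum of $r^{-1/4}|z|$ for $t\leq t_0+\tau$. By \eqref{K1},
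\begin{align*}
|z(t,r)|\lesssim D\int_0^1\min(r,\tau,r')\,(r')^{\frac14-q}\,dr'\lesssim D\,r^{1/4}\tau^{2-q}.
\end{align*}
Hence $D=0$ for small $\tau$, and uniqueness follows by iteration.

\emph{Existence.} Take $\chi\in C_c^\infty(\mathbb{R})$ with $\chi(u)=u$ on $[-1,1]$. The potentials $G(x,j\chi(u/j))$ are tame and uniformly admissible. Their Gibbs measures $\mu^j$ have uniformly bounded densities and converge to $\mu$ in total variation. Let $v^j=S(t)\phi+y^j$ be the corresponding solutions.

As in \cite{BB}, invariance gives $\|v^j(t,r)\|_{L^p(\mu^j)}\lesssim r^{1/2}$ for all $p<\infty$. The force is then $O(r^{(1-\alpha)/2})$ in $L^p(\mu^j)$. By \eqref{K2}, increments of $y^j$ over a distance $d$ are $O(d^{(5-\alpha)/2})$ in $L^p(\mu^j)$. Kolmogorov's criterion shows that $y^j$ is bounded in probability in $C^{1/2}([0,T]\times[0,1])$, for each $T$.

For a fixed datum, any subsequence along which this norm is bounded has a further subsequence converging to a solution. Together with uniqueness, this shows that $v^j$ converges in probability to a solution in the stated class. Invariance passes to the limit, and the flow property follows from uniqueness. \qed

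\section{Proof of Theorem \ref{thm2}: existence and smoothing}

\subsection{The Gibbs measure}

Let $\overline W$ be the mean of $W$, and let $W_2$ be the bounded trigonometric polynomial of mean zero with $W_2''=W-\overline W$. Subtracting $\overline Wr^{-1-\theta^2}$ from $g$ does not change $\mu_m$. On $[\frac12,1]$ the function $g$ is bounded. On $[0,\frac12]$ it suffices to argue for a Brownian motion $v_0$.

Put $\Psi(r,v)=r^{2\theta-\theta^2}W_2(r^{-\frac12-\theta}v)$. By It\^o's formula,
\begin{align*}
\int_{1/m}^{1/2}\big(g-\overline Wr^{-1-\theta^2}\big)dr=2\big[\Psi\big]_{1/m}^{1/2}-2\int_{1/m}^{1/2}\partial_v\Psi\,dv_0-2\int_{1/m}^{1/2}\partial_r\Psi\,dr.
\end{align*}
Here
\begin{align*}
|\partial_v\Psi|\lesssim r^{-\frac12+\theta-\theta^2},\qquad|\partial_r\Psi|\lesssim r^{-1+\theta-\theta^2}\big(1+r^{-1/2}|v_0(r)|\big).
\end{align*}
So each term converges in $L^2$ as $m\to\infty$, and has Gaussian tails uniformly in $m$. This proves (i).

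\subsection{Existence of Gibbs solutions}

The cut-off potentials $\one_{r>1/m}\,g$ are tame. Since $|b|\lesssim r^{-\frac32-\theta-\theta^2}$, estimate \eqref{K2} shows that the functions $v_m-S(t)\phi$ are equicontinuous on bounded time intervals, uniformly in $m$ and $\phi$. Let $\phi$ have law $\mu$. The laws of $(\phi,v_m)$ are then tight.

\emph{Every limit point is a Gibbs solution.} It is carried by solutions, by dominated convergence in \eqref{duh}. For $\psi\in C_c^\infty(0,1)$, the equation bounds the second time derivative of $\int v_m\psi\,dr$, so $\partial_tv_m(t)$ converges in law together with $v_m$. Invariance follows, since the flow of $v_m$ preserves $\mu_m$ and $\mu_m\to\mu$ in total variation.

Finally, let $F$ be a bounded continuous function of $v|_{C_T}$. The law of $\phi$ is fixed, so along the subsequence
\begin{align}
F(v_m)\rightharpoonup\int F\,d\mathbf{P}_\phi\quad\text{weakly in }L^2(\mu).\label{weak}
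\end{align}
Each $F(v_m)$ depends only on the datum in $r\leq T$. Hence so does the limit.

\subsection{Nonlinear smoothing}

The next proposition completes the proof of (ii).

\begin{proposition}\label{smooth}
There is an absolute constant $C_1$ such that, with $\sigma=\theta-C_1\theta^2$, every Gibbs solution has $y\in C^{\frac12+\sigma}(C_{1/2})$ almost surely.
\end{proposition}

\begin{proof}
\emph{Step 1: a local estimate.} In rescaled variables let
\begin{align*}
\mathcal{Q}=[\xi_1,\xi_1+\ell]\times[-\xi_1-\ell,-\xi_1],\qquad\xi_1\in[1,3],\quad\ell\leq1.
\end{align*}
The line $t=0$ is a diagonal of $\mathcal{Q}$. Let $F=NY$ on the half of $\mathcal{Q}$ where $t\geq0$, and $F=0$ on the other half. Then $F$ vanishes on the left and bottom sides of $\mathcal{Q}$. By \eqref{resc}, its rectangular increments are
\begin{align*}
F(J\times I)=-AN^2\sum_\lambda w_\lambda\iint_{J\times I}ae^{i\lambda kF}\,\one_{\xi+\eta\geq0}\,e^{i\kappa_\lambda(\beta(\xi)-\beta(\eta))}.
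\end{align*}
Let $X(\xi')$ be the supremum of $|F(J\times I)|(\ell^2/|I||J|)^{\gamma_+}$ over rectangles in $\mathcal{Q}\cap\{\xi\leq\xi'\}$. The mixed derivative of $F$ is bounded, so $X$ is continuous and starts from $0$.

While $X\leq1$, a fixed multiple of $ae^{i\lambda kF}$ satisfies the hypotheses of \eqref{young2}. If \eqref{g3} holds, we get
\begin{align}
F(J\times I)\la(|I||J|)^{\gamma_+},\label{local}
\end{align}
and hence $X\la\ell$. Choose $\ell=N^{-C\theta}$ with $C$ a large absolute constant. Then $X\leq\frac12$ whenever $X\leq1$, so \eqref{local} holds on all of $\mathcal{Q}$.

\emph{Step 2: invariance.} Away from $r=0$, d'Alembert's formula holds from any initial time $t_0$. The state at time $t_0$ has law $\mu$, whose density is in $L^2(\mu_F)$. So Step 1 applies to every time translate of $\mathcal{Q}$, except with probability $O(\exp(-\frac12N^{\theta/2}))$.

Take a Whitney decomposition of $\{r>0\}$ into squares with sides parallel to the null directions. Cut each square of size $\rho$ into $\la1$ squares of side a small multiple of $\ell\rho$. The part of each small square with $t\geq0$ lies in the upper half of a time translate of some $\mathcal{Q}$, at a scale comparable to $\rho$. At most $\rho^{-3}$ of these small squares meet $C_{1/2}$.

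By the Borel--Cantelli lemma, almost surely \eqref{local} applies in all but finitely many Whitney squares. In the remaining ones $b$ is bounded. Now return to the original variables. If a rectangle $J\times I\subset\{\xi\leq\frac12\}$ lies in a Whitney square of size $\rho$, and one of its sides is at most $d$, then
\begin{align}
\Big|\iint_{J\times I}\one_{t\geq0}\,b\Big|\leq C_\omega\,\rho^{\frac12+\theta-C\theta^2}\min(1,d/\rho)^{\gamma_+},\label{whit}
\end{align}
with $C$ absolute and $C_\omega$ finite almost surely.

\emph{Step 3: summation.} By \eqref{null}, an increment of $y$ of length $d$ in $\xi$ or $\eta$ is a sum of at most two integrals of $\one_{t\geq0}b$ over rectangles of width $d$. Each rectangle lies in a quadrant $\{\xi\geq s,\ \eta\leq s\}$. Such a quadrant meets $O(1)$ Whitney squares of each size. Summing \eqref{whit} over dyadic $\rho$ gives $O(d^{\frac12+\sigma})$, with $C_1=C+1$.
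\end{proof}

\section{Proof of Theorem \ref{thm2}: spontaneous stochasticity}

\subsection{A pair of solutions}

Fix a Gibbs solution and work on $C_{1/2}$. There $\mathbf{P}_\phi$ depends only on $\beta|_{[-1/2,1/2]}$, and we write $\mathbf{P}_\beta$. By (i), we may use $\Pp$ in place of $\mu$ without changing the null sets.

Fix $\chi\in C_c^\infty(0,\frac12)$ equal to $1$ on $[\frac18,\frac14]$. For a small dyadic number $\rho_0$, put
\begin{align}
h(\eta)=\rho_0^{\frac12+\sigma-\theta^2}\chi(\eta/\rho_0).\label{h}
\end{align}
Then $\|h'\|_{L^2}\to0$ as $\rho_0\to0$. By the Cameron--Martin theorem, the law of $\beta+h$ is equivalent to $\Pp$ and tends to it in total variation.

Sample $\beta$ from $\Pp$. Given $\beta$, sample $v$ from $\mathbf{P}_\beta$ and $\tilde v$ from $\mathbf{P}_{\beta+h}$, independently. Let $y,\tilde y$ be their nonlinear parts. Let $H(\xi)$ be the sum of the $C^{\frac12+\sigma}(C_\xi)$ norms of $y$ and $\tilde y$.

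Let $\mathcal{F}_\xi$ be the usual augmentation of the filtration generated by $\beta|_{[-1/2,\xi]}$ and by $(v,\tilde v)|_{C_\xi}$. By finite speed of propagation, $\beta$ is an $\mathcal{F}_\xi$-Brownian motion for $\xi\geq0$. This is the only place where we use that property, apart from the definition of $\mathbf{P}_\beta$. Since $b$ is Lipschitz in $v$ away from $r=0$, Gronwall's inequality in \eqref{null} gives $v=\tilde v$ for $\eta\leq-\rho_0/2$.

Now fix a small $\rho\geq\rho_0$ and rescale, including the filtration. All estimates below are uniform in $\rho_0$. Define the stopping time
\begin{align*}
\xi_*=\min\big(4,\ \inf\{\xi\geq1:H(\rho\xi)>N^\theta\text{ or }|\beta(\xi)|>N^\theta\}\big),
\end{align*}
and put $\xi_*=1$ if $\Omega_\rho$ fails. For $\xi\geq1$ we write
\begin{align*}
V=\beta(\xi)-\beta(\eta)+Y,\qquad\tilde V=\beta(\xi)-\beta(\eta)+\tilde Y,
\end{align*}
where $\tilde Y$ includes the term $-\rho^{-1/2}h(\rho\eta)$. The functions $y,\tilde y$ vanish at $t=0$, and $\theta-\sigma=C_1\theta^2$. So, on $-\xi\leq\eta\leq\frac12$,
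\begin{align}
\|NY(\xi,\cdot)\|+\|N\tilde Y(\xi,\cdot)\|\leq A^{C_0}\qquad\text{for }1\leq\xi<\xi_*,\label{slow}
\end{align}
with $C_0=C_1+3$. This constant does not depend on $n$. We now fix $n>40C_0+1$.

Measure the difference in wavelengths by $Z=N(V-\tilde V)$, and set
\begin{align*}
\Gamma(\xi,\eta)=128\sum_{\lambda\in\Lambda}\frac{a^2|w_\lambda|^2}{(\lambda k)^4}\big(1-\cos(\lambda kZ)\big),\qquad Q(\xi,\eta)=\int_{-1/2}^\eta\Gamma(\xi,\eta')\,d\eta'.
\end{align*}
By Lemma \ref{dio} and \eqref{slow}, for large $N$,
\begin{align}
A^{-1/20}\min(Z^2,1)\leq\Gamma\lesssim1\qquad\text{for }\xi<\xi_*.\label{Gam}
\end{align}

\subsection{Approximation by martingales}

The next proposition says that $Z$ behaves like a solution of $\partial_\xi\partial_\eta Z=A\sqrt\Gamma\,\dot{\mathcal{W}}$, with $\dot{\mathcal{W}}$ a space-time white noise.

\begin{proposition}\label{mart}
There are martingales $M_\eta(\xi)=\int_1^{\min(\xi,\xi_*)}S_\eta\,d\beta$, $|\eta|\leq\frac12$, with jointly measurable integrands $S_\eta\la1$, such that for all $\eta\leq\eta'$ the random variables
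\begin{gather}
\sup_{1\leq\xi\leq\xi_*}\big|Z(\xi,\eta)-Z(1,\eta)-M_\eta(\xi)\big|,\label{m1}\\
\sup_{1\leq\xi\leq\xi_*}\Big|\langle M_\eta,M_{\eta'}\rangle_\xi-A^2\int_1^\xi Q(\xi',\eta)\,d\xi'\Big|\label{m2}
\end{gather}
have $L^4$ norm at most $N^{-1/200}$.
\end{proposition}

The proof rests on an averaging lemma. Put $\tau=N^{-3/2}$. Fix $\xi_0\in[1,4]$ and $\lambda,\lambda'\in\Lambda$. Evaluating $k$ and $\kappa$ at $\xi=\xi_0$, set
\begin{align*}
E_\lambda(\eta)=e^{i\kappa_\lambda(\eta)(\beta(\xi_0)-\beta(\eta))},\qquad\mathcal{K}(\eta,\eta')=e^{-\frac\tau4(\kappa_\lambda(\eta)+\kappa_{\lambda'}(\eta'))^2}.
\end{align*}
Note that $\mathcal{K}$ is the mean of $\exp\big(i(\kappa_\lambda(\eta)+\kappa_{\lambda'}(\eta'))\zeta\big)$, where $\zeta$ is a centered Gaussian of variance $\tau/2$.

\begin{lemma}\label{avg}
Let $f_1,f_2$ be random functions on fixed intervals $I_1,I_2\subset[-4,\frac12]$, with $\|f_i\|\la1$. Suppose that they vanish unless $\Omega_\rho$ holds and $|\beta(\xi_0)|\leq N^\theta$. Then
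\begin{multline*}
\E\,\Big|N^2\iint_{I_1\times I_2}\one_{\eta'<\eta}\,(f_1E_\lambda)(\eta)\,(f_2E_{\lambda'})(\eta')\,\mathcal{K}\,d\eta d\eta'\\
-\one_{\lambda'=-\lambda}\int_{I_1\cap I_2}\frac{4f_1f_2}{(\lambda k)^2}\,d\eta\Big|\la N^{-1/16}.
\end{multline*}
\end{lemma}

No adaptedness of $f_1,f_2$ is assumed. This matters because, after reflection at the origin, $Y(\xi,\cdot)$ is adapted in neither direction of $\eta$.

\begin{proof}
Let $\ell=N^{-1/8}$. Cut $[-4,\frac12]$ along a grid of mesh $\ell$ and at the endpoints of $I_1,I_2$. We have $\mathcal{K}\leq\exp(-N^\theta)$ unless $\lambda k(\eta)+\lambda'k(\eta')\la N^{-1/4}$. Since $\partial_\eta k\sim1$, this condition confines $(\eta,\eta')$ to a band of width $\la N^{-1/4}$ around a curve of slope comparable to $1$. So only $O(1/\ell)$ pairs of cells $I\subset I_1$, $I'\subset I_2$ contribute. Fix such a pair.

\emph{Step 1: freezing $f_1$ and $f_2$.} Write $\mathcal{K}$ as a mean over $\zeta$. The values $|\zeta|>1$ are negligible. For $|\zeta|\leq1$, absorb the factors $e^{i\kappa\zeta}$ into $E_\lambda$ and $E_{\lambda'}$, so that \eqref{g2} still applies.

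Let $P(\eta)=N\int_{I'}\one_{\eta'<\eta}f_2E_{\lambda'}\,d\eta'$. Define $P^0$ in the same way, with $f_2$ replaced by its value at the left endpoint of $I'$. By \eqref{g2}, on $I$ both functions have supremum $\la\ell^{\gamma_+}$ and seminorm $\la\ell^{\gamma_+-\gamma_-}$. Their difference satisfies these bounds with an extra factor $\ell^{\gamma_-}$. Hence $f_1P-f_1(\eta_I)P^0$ has supremum $\la\ell^{\gamma_++\gamma_-}$ and seminorm $\la\ell^{\gamma_+}$.

By \eqref{g2} once more, freezing $f_1,f_2$ on $I\times I'$ costs $\la\ell^{2\gamma_++\gamma_-}\leq\ell^{3/2}$. The total cost is $\la\ell^{1/2}=N^{-1/16}$. Freezing $f_1f_2$ in the single integral costs $\la\ell^{\gamma_-}\la N^{-1/16}$.

\emph{Step 2: the Gaussian functional.} It remains to show that, for each pair,
\begin{align}
\Big\|N^2\int_{I'}F\,E_{\lambda'}\,d\eta'-\one_{\lambda'=-\lambda}\int_{I\cap I'}\frac4{(\lambda k)^2}\,d\eta\Big\|_{L^2(\Pp)}\la N^{-3/16},\label{cell}
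\end{align}
where $F(\eta')=\int_I\one_{\eta>\eta'}E_\lambda(\eta)\mathcal{K}(\eta,\eta')\,d\eta$.

As $\eta'$ decreases, $\beta(\xi_0)-\beta(\eta')$ is a Brownian motion, and $F$ is adapted to it. As a function of $\eta$, the kernel $\mathcal{K}$ has variation at most $2$, and is negligible outside an interval of length $\la N^{-1/4}$. The function $\partial_{\eta'}\mathcal{K}$ has supremum and variation $O(N^{1/4})$. So \eqref{g1} and integration by parts give, with overwhelming probability,
\begin{align*}
F\la N^{-9/8},\qquad-F'(\eta')-\one_I(\eta')E_\lambda(\eta')\mathcal{K}(\eta',\eta')\la N^{-3/4}.
\end{align*}
The trivial bounds on the exceptional event show that these estimates hold in $L^4(\Pp)$.

Apply \eqref{ito} to $E_{\lambda'}$ in the direction of decreasing $\eta'$, multiply by $N^2F$, and integrate the $de$ term by parts. In $L^2(\Pp)$, the martingale term is $\la N\cdot N^{-9/8}\ell^{1/2}=N^{-3/16}$. The last term of \eqref{ito} contributes $\la N\cdot N^{-9/8}\ell=N^{-1/4}$. The $de$ term equals
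\begin{align*}
\int_{I\cap I'}\frac4{(\lambda'k)^2}\,E_\lambda E_{\lambda'}\,\mathcal{K}(\eta,\eta)\,d\eta
\end{align*}
up to an error $\la N^{-3/4}$. If $\lambda'=-\lambda$, then $E_\lambda E_{\lambda'}\mathcal{K}(\eta,\eta)=1$. Otherwise $\mathcal{K}(\eta,\eta)\leq\exp(-cN^{1/2})$. This proves \eqref{cell}, and we sum over the $O(N^{1/8})$ pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mart}]
\emph{Step 1: It\^o's formula.} Let $e_\lambda=\exp(i\kappa_\lambda V)$. By \eqref{null},
\begin{align}
U:=\partial_\xi Y=-AN\sum_\lambda\int_{-\xi}^\eta aw_\lambda e_\lambda\,d\eta'.\label{U}
\end{align}
Tildes denote the same objects for $\tilde v$. For $\xi<\xi_*$, \eqref{slow} gives $\|\exp(i\kappa_\lambda Y)\|\la1$. Therefore \eqref{g2} holds with $e_\lambda$ in place of $E$, and in particular $\|U\|\la1$. The same is true for $\tilde e_\lambda$ and $\tilde U$.

Since $V=\tilde V$ for $\eta\leq-\frac12$,
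\begin{align*}
Z(\xi,\eta)-Z(1,\eta)=-AN^2\sum_\lambda\int_1^\xi\int_{-1/2}^\eta aw_\lambda(e_\lambda-\tilde e_\lambda)\,d\eta'd\xi'.
\end{align*}
Put $c_\lambda=4Aaw_\lambda(\lambda k)^{-2}$ and apply \eqref{ito} for each $\eta'$. After an integration by parts in $\xi$, the $de$ terms are $\la N^{-1}$, by \eqref{g2}. Thus, for $\xi\leq\xi_*$,
\begin{align}
Z(\xi,\eta)-Z(1,\eta)-\int_1^\xi S_\eta\,d\beta-\int_1^\xi(D_\eta-\tilde D_\eta)\,d\xi'\la N^{-1},\label{dec}
\end{align}
where
\begin{align*}
S_\eta&=-i\sum_\lambda\int_{-1/2}^\eta c_\lambda\kappa_\lambda(e_\lambda-\tilde e_\lambda)\,d\eta',\\
D_\eta&=-i\sum_\lambda\int_{-1/2}^\eta c_\lambda\big(\kappa_\lambda U+V\partial_\xi\kappa_\lambda\big)e_\lambda\,d\eta'.
\end{align*}
These are real, and are $\la1$ by \eqref{g2}. The bracket of $M_\eta$ and $M_{\eta'}$ is $\int\frac12S_\eta S_{\eta'}\,d\xi$.

Let $X$ be one of $D_\eta$, $\tilde D_\eta$ and $\frac12S_\eta S_{\eta'}$. Put $\overline X=0$ in the first two cases and $\overline X=A^2Q(\cdot,\eta)$ in the third. We claim that for each fixed $\xi$,
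\begin{align}
\E\,\Big|\int_1^{\min(\xi,\xi_*)}(X-\overline X)\,d\xi'\Big|\la N^{-1/16}.\label{claim}
\end{align}
The integrand is $\la1$. So a net of $N^{1/32}$ values of $\xi$ shows that the supremum over $\xi$ is $\la N^{-1/32}$ in $L^1$, and hence $\la N^{-1/128}$ in $L^4$. For small $\theta$, the proposition follows from this and \eqref{dec}.

\emph{Step 2: freezing the solution.} For $\xi\geq1+\tau$, let $\xi_0=\xi-\tau$ and $\zeta=\beta(\xi)-\beta(\xi_0)$. Define $X^0(\xi)$ by the same formula as $X(\xi)$, with $U$ expanded by \eqref{U}, but with two changes. All coefficients, and the lower limit in \eqref{U}, are evaluated at $\xi_0$. The functions $V(\xi,\cdot)$ and $\tilde V(\xi,\cdot)$ are replaced by $V(\xi_0,\cdot)+\zeta$ and $\tilde V(\xi_0,\cdot)+\zeta$.

For $\xi<\xi_*$ we have $\|Y(\xi,\cdot)-Y(\xi_0,\cdot)\|\la\tau$ and $\|V\|\la1$. So the phases $\kappa_\lambda V$ change by $\la N\tau=N^{-1/2}$ in the norm $\|\cdot\|$. The change of the lower limit alters $U$ by $O(AN\tau)$. Applying \eqref{g2} to the inner and then to the outer integral gives
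\begin{align}
X(\xi)-X^0(\xi)\la N^{-1/2}\qquad\text{for }\xi<\xi_*.\label{fr}
\end{align}
Also $X^0(\xi)\la1$ when $\xi_0<\xi_*$ and $|\zeta|\leq1$, while the values $|\zeta|>1$ are negligible.

\emph{Step 3: averaging.} The increment $\zeta$ is independent of $\mathcal{F}_{\xi_0}$. We compute $\E[X^0(\xi)|\mathcal{F}_{\xi_0}]$ on $\{\xi_0<\xi_*\}$. The term containing $V\partial_\xi\kappa_\lambda$ is linear in $e_\lambda$, and acquires the factor $\exp(-\tau\kappa_\lambda^2/4)\leq\exp(-cN^{1/2})$. All other terms are bilinear, and have the form treated in Lemma \ref{avg}.

For $D_\eta$ we apply the lemma with
\begin{align*}
f_1=i\lambda kc_\lambda e^{i\kappa_\lambda Y},\qquad f_2=Aaw_{\lambda'}e^{i\kappa_{\lambda'}Y}.
\end{align*}
The main term is $16iA^2\sum_\lambda\int a^2|w_\lambda|^2(\lambda k)^{-3}$. It vanishes because the summand is odd in $\lambda$. The same holds for $\tilde D_\eta$.

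For $\frac12S_\eta S_{\eta'}$ we split the double integral into its two ordered parts. We take $f_1=f_\lambda$ and $f_2=f_{\lambda'}$, where
\begin{align*}
f_\lambda=-i\lambda kc_\lambda\big(e^{i\kappa_\lambda Y}-e^{i\kappa_\lambda\tilde Y}\big)=\overline{f_{-\lambda}}.
\end{align*}
The main term is
\begin{align*}
\sum_\lambda\int_{-1/2}^\eta\frac{4|f_\lambda|^2}{(\lambda k)^2}=8\sum_\lambda\int_{-1/2}^\eta|c_\lambda|^2\big(1-\cos(\lambda kZ)\big)=A^2Q(\xi_0,\eta).
\end{align*}
In all three cases, therefore,
\begin{align}
\E\Big[\one_{\xi_0<\xi_*}\big|\E[X^0(\xi)|\mathcal{F}_{\xi_0}]-\overline X(\xi_0)\big|\Big]\la N^{-1/16}.\label{av}
\end{align}

The variables $\one_{\xi_0<\xi_*}\big(X^0(\xi)-\E[X^0(\xi)|\mathcal{F}_{\xi_0}]\big)$ are $\la1$ in $L^2$. They are orthogonal for values of $\xi$ more than $\tau$ apart. So their integral over any interval is $\la\tau^{1/2}$ in $L^2$. Shifting the limits of integration by $\tau$ costs $\la\tau$. Together with \eqref{fr} and \eqref{av}, this proves \eqref{claim}.
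\end{proof}

\subsection{Passage from one scale to the next}

In the original variables, let $\mathcal{E}(\rho)$ be the event that $|v-\tilde v|\geq\rho^{\frac12+\theta}$ on at least half of the rectangle
\begin{align*}
\rho\leq\xi\leq2\rho,\qquad\rho/8\leq\eta\leq\rho/4.
\end{align*}

\begin{proposition}\label{step}
$\Pp\big((\mathcal{E}(\rho)\cap\{\xi_*=4\})\setminus\mathcal{E}(2\rho)\big)\lesssim A^{-1/20}$.
\end{proposition}

\begin{proof}
We use rescaled variables. For small $\theta$, the error $N^{-1/200}$ in Proposition \ref{mart} is at most $A^{-10}$. On $\mathcal{E}(\rho)\cap\{\xi_*=4\}$, the bound \eqref{Gam} gives
\begin{align}
\int_1^2\int_{1/8}^{1/4}\Gamma\,d\eta d\xi\gtrsim A^{-1/20}.\label{hyp}
\end{align}

\emph{Step 1: the difference persists on the old rays.} Let $d=A^{-2-1/10}$ and $I=[\frac18,\frac14-d]$. For $\eta\in I$, set
\begin{align*}
\Delta_\eta(\xi)=Z(\xi,\eta+d)-Z(\xi,\eta),\qquad L_\eta=M_{\eta+d}-M_\eta.
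\end{align*}
Proposition \ref{mart} gives the following, up to errors whose supremum over $\xi\leq\xi_*$ is $O(A^{-10})$ in $L^4$:
\begin{align}
\Delta_\eta=\Delta_\eta(1)+L_\eta,\qquad\langle L_\eta\rangle_\xi=A^2\int_1^\xi\int_\eta^{\eta+d}\Gamma,\label{br}
\end{align}
and $\langle L_\eta,L_{\eta'}\rangle=0$ when $|\eta-\eta'|\geq d$. Since $A^2d=A^{-1/10}$, the Burkholder inequality yields $\E\sup L_\eta^4\lesssim A^{-1/5}$.

Let $X_\eta=\Delta_\eta(1)\one_{|\Delta_\eta(1)|\leq2}+L_\eta$. By considering the cases $|L_\eta|>1$ and $|L_\eta|\leq1$, we find
\begin{align}
\min\big((\Delta_\eta(1)+L_\eta)^2,1\big)\geq\tfrac19X_\eta^2-L_\eta^4.\label{elem}
\end{align}
By It\^o's formula,
\begin{align}
\int_IX_\eta^2\,d\eta\geq\int_I\langle L_\eta\rangle\,d\eta+2\mathcal{N},\qquad\mathcal{N}(\xi)=\int_I\int_1^\xi X_\eta\,dL_\eta\,d\eta.\label{sq}
\end{align}
The martingale $\mathcal{N}$ is small because the increments $L_\eta$ are nearly orthogonal. Indeed,
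\begin{align*}
\E\,\mathcal{N}(4)^2=\iint_{I\times I}\E\int_1^4X_\eta X_{\eta'}\,dP_{\eta,\eta'}\,d\eta d\eta',\qquad P_{\eta,\eta'}=\langle L_\eta,L_{\eta'}\rangle.
\end{align*}
For $|\eta-\eta'|<d$ the inner expectation is $O(1)$, by the Kunita--Watanabe inequality. For $|\eta-\eta'|\geq d$, integration by parts shows that it equals the mean of $X_\eta X_{\eta'}P_{\eta,\eta'}-\frac12P_{\eta,\eta'}^2$ at $\xi=4$. This is $O(A^{-10})$. By Doob's inequality, $\E\sup|\mathcal{N}|\lesssim A^{-1}$.

By \eqref{hyp} and \eqref{br}, the main term of $\int_I\langle L_\eta\rangle_\xi\,d\eta$ is $\gtrsim A^{-3/20}$ for every $\xi\geq2$. The other terms in \eqref{br}, \eqref{elem} and \eqref{sq}, after taking the supremum in $\xi$ and integrating in $\eta$, have mean $O(A^{-1/5})$. So Markov's inequality gives an event $\mathcal{A}\subset\mathcal{E}(\rho)\cap\{\xi_*=4\}$, obtained by removing a set of probability $O(A^{-1/20})$, on which
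\begin{align*}
\int_I\min(\Delta_\eta(\xi)^2,1)\,d\eta\gtrsim A^{-3/20}\qquad\text{for all }2\leq\xi\leq4.
\end{align*}
The left side is at most $4\int_{1/8}^{1/4}\min(Z^2,1)\,d\eta$. By \eqref{Gam}, on $\mathcal{A}$ we have
\begin{align}
Q(\xi,\eta)\gtrsim A^{-1/5}\qquad\text{for }2\leq\xi<4,\quad\tfrac14\leq\eta\leq\tfrac12.\label{Qlow}
\end{align}

\emph{Step 2: the difference spreads to the new rays.} Fix $\eta\in[\frac14,\frac12]$, and put $X=Z(1,\eta)+M_\eta$. Choose a convex function $\psi$ with $\psi''\in C_c^\infty$ and $\psi''\geq1$ on $[-3,3]$. It is Lipschitz, so by It\^o's formula and \eqref{m2},
\begin{align*}
\E\int_1^4\psi''(X)\,d\langle M_\eta\rangle\lesssim\E|M_\eta(4)|\lesssim A.
\end{align*}
Let $P=\langle M_\eta\rangle-A^2\int_1^{\min(\xi,\xi_*)}Q$. Integrating by parts,
\begin{align*}
\E\int_1^4\psi''(X)\,dP=\E\big[\psi''(X(4))P(4)\big]-\frac12\,\E\int_1^4P\,\psi''''(X)\,d\langle M_\eta\rangle=O(A^{-8}).
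\end{align*}
Therefore
\begin{align*}
\E\int_1^{\xi_*}\one_{|X|\leq3}\,Q(\xi,\eta)\,d\xi\lesssim A^{-1}.
\end{align*}
Now use \eqref{Qlow} and \eqref{m1}, and integrate in $\eta$. We obtain
\begin{align*}
\E\Big[\one_{\mathcal{A}}\,\big|\{(\xi,\eta)\in[2,4]\times[\tfrac14,\tfrac12]:|Z|<2\}\big|\Big]\lesssim A^{-4/5}.
\end{align*}
So on $\mathcal{A}$, outside a set of probability $O(A^{-4/5})$, we have $|Z|\geq2$ on half of this rectangle. There $|v-\tilde v|\geq2\rho^{\frac12+\theta}\geq(2\rho)^{\frac12+\theta}$, and so $\mathcal{E}(2\rho)$ holds.
\end{proof}

\subsection{Conclusion of the proof}

Fix a small dyadic $\rho_1$, and work on the event $\{H(\frac12)\leq\rho_1^{-\theta^2}\}$. On the rectangle defining $\mathcal{E}(\rho_0)$, \eqref{h} gives
\begin{align*}
v-\tilde v=\rho_0^{\frac12+\sigma-\theta^2}+y-\tilde y,\qquad|y|+|\tilde y|\lesssim\rho_1^{-\theta^2}\rho_0^{\frac12+\sigma}.
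\end{align*}
Since $\sigma<\theta$, the event $\mathcal{E}(\rho_0)$ holds once $\rho_0$ is small enough.

At each dyadic scale $\rho\in[\rho_0,\rho_1]$ we have $H(\frac12)\leq N^\theta$. So $\xi_*=4$, outside an event of probability $O(\exp(-N^{\theta/2}))$. The errors $A^{-1/20}=\rho^{\theta^2/20}$ in Proposition \ref{step} form a geometric series. Hence
\begin{align*}
\Pp\big(\mathcal{E}(\rho_1)^c\big)\leq\Pp\big(H(\tfrac12)>\rho_1^{-\theta^2}\big)+C\rho_1^{\theta^2/20}.
\end{align*}
As $\rho_0\to0$, the law of $\tilde y$ tends to that of $y$ in total variation. By Proposition \ref{smooth}, there is therefore a function $\epsilon(\rho_1)$, tending to $0$ as $\rho_1\to0$, such that
\begin{align}
\liminf_{\rho_0\to0}\ \Pp\Big(\sup_{C_{2\rho_1}}|v-\tilde v|\geq\rho_1^{\frac12+\theta}\Big)\geq1-\epsilon(\rho_1).\label{butter}
\end{align}

It remains to remove the perturbation. Let $F$ be a bounded continuous function of $v|_{C_{1/2}}$, and put $f(\beta)=\int F\,d\mathbf{P}_\beta$. Then $f(\beta+h)\to f(\beta)$ in $L^1(\Pp)$. To see this, approximate $f$ in $L^1$ by continuous functions with the same bound, and use the convergence of the law of $\beta+h$ in total variation.

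The laws of $(v,\tilde v)$ are tight. So they converge weakly to the law of a pair $(v,v^*)$ sampled independently from the \emph{same} kernel $\mathbf{P}_\beta$. The event in \eqref{butter} is closed. For $2\rho_1\leq T$ it follows that
\begin{align*}
\Pp(v=v^*\text{ on }C_T)\leq\epsilon(\rho_1).
\end{align*}
Letting $\rho_1\to0$ shows that this probability is zero. But it is the mean of the sum of the squared masses of the atoms of the law of $v|_{C_T}$ under $\mathbf{P}_\beta$. So there are almost surely no atoms. This proves (iii), and completes the proof of Theorem \ref{thm2}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first two claims follow at once from (ii) and (iii). For the third, suppose that a subsequence of $(v_m)$ converges uniformly on $C_T$ for all $\phi$ in a set of positive measure. Pass to a further subsequence whose laws converge to a Gibbs solution, as in Section 4.2. By \eqref{weak}, the law of $v|_{C_T}$ under $\mathbf{P}_\phi$ is a Dirac mass for almost every $\phi$ in that set. This contradicts (iii).
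\end{proof}

We close with an observation on \eqref{butter}. The perturbation \eqref{h} of the datum is smooth, its support shrinks to the origin, and its energy norm tends to zero. Nevertheless, with high probability it changes the solution by a fixed amount within a fixed time. This is the finite predictability horizon envisaged in \cite{L}, here for a Hamiltonian equation in thermal equilibrium.

\end{document}
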